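\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, geometry, hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\title{Nonstandard splitting homomorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Splitting homomorphisms, due to Stallings and Jaco, record a Heegaard splitting as a pair of surjections onto a free group. In this language, theorems of Waldhausen and Perelman say that the genus $n$ surface group maps onto $F_n\times F_n$ in only one way, up to automorphisms. Grigorchuk and Kurchanov conjectured that the same holds for the free group $F_{2n}$, a statement which implies the Andrews--Curtis Conjecture. We disprove their conjecture for every $n\geq 3$ by constructing infinitely many inequivalent surjections $F_{2n}\to F_n\times F_n$. Each coordinate of our examples kills the boundary of a nonorientable surface, and the two surfaces differ by a large twist. The main step is to show that no basis of $F_{2n}$ can undo this twist.
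\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

This paper concerns surjections from the free group $F_{2n}$ onto the direct product $F_n\times F_n$, which we call \emph{free splitting homomorphisms}. They are modeled on the description of Heegaard splittings given by Stallings and Jaco \cite{Stallings66, Jaco}. That description was carried to dimension four by Abrams, Gay, and Kirby \cite{AGK}, and to manifolds with boundary by Castro, Joseph, and McFaddin \cite{CJM}. In the relative theory the central surface has boundary, so its fundamental group is free, and the topology is remembered by a condition on the boundary words. A surjection satisfying this condition is induced by a compression body, and gluing compression bodies corresponds to taking pushouts. In particular, if both coordinates of a free splitting homomorphism kill the boundary of one punctured orientable surface, then it describes a Heegaard splitting of a homotopy $3$--sphere. It is therefore equivalent to the \emph{standard} surjection $F_n*F_n\to F_n\times F_n$.

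Grigorchuk and Kurchanov \cite{GK} conjectured that no boundary condition is needed: every free splitting homomorphism should be equivalent to the standard one. They showed that this would imply the Andrews--Curtis Conjecture \cite{AC}. Pairs of surjections between free groups had earlier been related to balanced presentations by Craggs \cite{Craggs}. We know of no previous counterexample to the conjecture of Grigorchuk and Kurchanov, in any rank.

\begin{theorem*}[see \ref{thm:main}]
For every $n\geq 3$, there are infinitely many surjections $F_{2n}\to F_n\times F_n$, no two of which are related by automorphisms of $F_{2n}$ and of $F_n\times F_n$. In particular, the Grigorchuk--Kurchanov Conjecture is false for every $n\geq3$.
\end{theorem*}

Thus $F_n\times F_n$ has infinitely many Nielsen classes of generating sets of minimal size. The theorem leaves open the case $n=2$, and it does not disprove the Andrews--Curtis Conjecture, for which we refer to \cite{Lackenby, FM} for recent work.

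Our examples keep the boundary condition of \cite{CJM}, but impose it on the two coordinates using two different surfaces. The boundary words are $t_1^{-2}\lambda$ and $t_2^{-2}\lambda$, where $\lambda$ bounds a subsurface common to both. The pushout then satisfies the Klein bottle relation $t_1^2=t_2^2$. We arrange for it to be generated by $t_1$ and $t_2$, so that it is solvable and its triviality is a matter of homology. This leaves room for $t_1$ and $t_2$ to differ by a high power of $\lambda$.

To tell the examples apart, we ask how short two primitive elements, one from the kernel of each coordinate, can be in a common basis. For the standard surjection both can have length one.

\begin{theorem*}[see \ref{thm:complexity}]
For every $n\geq3$ there are a constant $K$ and explicit free splitting homomorphisms $f^r=(f_1,f_2)$, $r\geq5$, with the following property. If $p_1\in\ker f_1$ and $p_2\in\ker f_2$ are primitive, then in every basis of $F_{2n}$ at least one of them has length at least $r/K$.
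\end{theorem*}

Several ideas in the proof have antecedents. Twisting along a curve with incompressible complement is the method by which Casson and Gordon produced strongly irreducible Heegaard splittings (see the appendix of \cite{MS}). Killing a two-generator group with a long relator which forces the quotient to be abelian appears in \cite{SWW}. Our measure of twisting is close to the relative twisting of Clay and Pettet \cite{CP} and to the counting functions of Brooks \cite{Brooks}. Finally, we use Whitehead's cut vertex argument \cite{Whitehead} in the form given by Heusener and Weidmann \cite{HW}.

\subsection*{Organization} Section~\ref{section:splittings} reviews splitting homomorphisms, states the conjecture, and defines our invariant. In Section~\ref{section:construction}, we build the maps $f^r$ and show that they are surjective. Section~\ref{section:twisting} proves the two theorems above. We write out the case $n=3$ in Section~\ref{section:examples} and close with open problems in Section~\ref{section:remarks}.

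\subsection*{Conventions and Notation} We write $[x,y]=xyx^{-1}y^{-1}$. An element of a free group is \emph{primitive} if it belongs to some basis. Given a basis $Z$, we set $Z^{\pm}=Z\cup Z^{-1}$ and write $|g|$ for word length. In a Cayley tree, $[\xi,\xi']$ denotes the geodesic from $\xi$ to $\xi'$. We use labeled graphs and folds as in \cite{Stallings83}.

\section{Splitting homomorphisms}
\label{section:splittings}

Let $n\geq2$, and let $F$ be a free group of rank $2n$. Given surjections $f_1,f_2:F\to F_n$ with kernels $N_1,N_2$, their pushout is $F/N_1N_2$. The map $(f_1,f_2):F\to F_n\times F_n$ is surjective exactly when this pushout is trivial.

\begin{definition}
A \emph{free splitting homomorphism} is a surjection $f=(f_1,f_2):F\to F_n\times F_n$. Two such maps are \emph{equivalent} if they differ by an automorphism of $F$ and an automorphism of $F_n\times F_n$. We call $f$ \emph{standard} if it is equivalent to the natural map $F_n*F_n\to F_n\times F_n$.
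\end{definition}

\begin{remark}[Relation to Heegaard splittings]\label{rem:heegaard}
Identify $F$ with the fundamental group of an orientable genus $n$ surface with one boundary component, and let $\rho$ be the boundary word. A surjection $F\to F_n$ which kills $\rho$ is induced by a compression body from this surface to a disk. This is the case $(p,b)=(0,1)$ of \cite[Lem.~3.5]{CJM}; see \cite{Jaco, LR} for closed surfaces. If both coordinates of a free splitting homomorphism $f$ kill $\rho$, then capping off the two compression bodies gives a Heegaard splitting of a closed, simply connected $3$--manifold. By Perelman's theorem \cite{MT} this manifold is $S^3$, and by Waldhausen's theorem \cite{Waldhausen} the splitting is the standard one. Hence $f$ is standard.
\end{remark}

\begin{conjecture}[Grigorchuk--Kurchanov \cite{GK}]\label{conj:GK}
Every free splitting homomorphism is standard.
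\end{conjecture}

By Nielsen reduction, each $N_i$ contains a primitive element of $F$. We may therefore make the following definition.

\begin{definition}
The \emph{complexity} $\kappa(f)$ is the least $N$ for which there are a basis $Y$ of $F$ and primitive elements $p_1\in N_1$ and $p_2\in N_2$, each of length at most $N$ in $Y$.
\end{definition}

The elements of $F_n\times F_n$ with nonabelian centralizer are those lying in one of the two factors. Thus every automorphism of $F_n\times F_n$ preserves or interchanges the factors, and equivalent maps have the same complexity. A standard map has complexity $1$.

\section{Splitting homomorphisms from two surfaces}
\label{section:construction}

For the rest of the paper, fix $n\geq3$ and put $m=n-2$. We fix the following groups and words:
\begin{itemize}
\item $C$ is the free group of rank $2n-1$ with basis $X=\{a_1,b_1,\dots,a_m,b_m,c,x,y\}$,
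\item $\lambda=a_1^2b_1^2\cdots a_m^2b_m^2\,c^2\,[x,y]\in C$,
\item $F=C*\langle t\rangle$, which is free of rank $2n$,
\item $H$ is the free group of rank $n$ with basis $\{d_1,\dots,d_m,s,w\}$.
\end{itemize}
Thus $C$ is the fundamental group of a nonorientable surface with boundary word $\lambda$, and $F$ is the fundamental group of a larger one with boundary word $t^{-2}\lambda$. The main result of this section is Theorem~\ref{thm:surjective}.

\subsection{A family of surjections}

Let $\mathbf r=(r_1,\dots,r_m)$ be integers with $r_1\geq3$ and $|r_i|\geq2$ for all $i$. Define elements of $H$ by
\[
v_m=sws^{-2}w^{-1},\qquad v_{i-1}=d_i^{r_i}v_i\quad(1\leq i\leq m),\qquad \tau=v_0.
\]
The word $\tau$ is cyclically reduced. It is not a proper power, since it contains the letter $w$ only once. Define $\varphi=\varphi_{\mathbf r}:F\to H$ by
\[
a_i\mapsto v_{i-1}d_i^{-1},\quad b_i\mapsto d_iv_i^{-1},\quad c\mapsto sws^{-1}w^{-1}s^{-1},\quad x\mapsto s^2,\quad y\mapsto w,\quad t\mapsto\tau .
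\]
We also define elements of $F$ by $V_0=t$, $V_i=(a_ib_i)^{-1}V_{i-1}$, and $D_i=a_i^{-1}V_{i-1}$.

\begin{lemma}\label{lem:relations}
The map $\varphi$ is surjective, and the following relations hold in $F/\ker\varphi$:
\begin{equation}\label{eq:relations}
t^2=\lambda,\qquad a_ib_i=D_i^{r_i}\quad(1\leq i\leq m),\qquad x=(c^{-2}V_m)^2 .
\end{equation}
Moreover, $V_m=c$ in the abelianization of $F/\ker\varphi$.
\end{lemma}

\begin{proof}
We have $\varphi(a_ib_i)=d_i^{r_i}$, so $\varphi(V_i)=v_i$ and $\varphi(D_i)=d_i$. Also $\varphi(c^2)=v_ms^{-1}$, so $\varphi(c^{-2}V_m)=s$. This gives surjectivity and the last two relations. For the first, we compute
\[
\varphi(c^2[x,y])=v_ms^{-1}\cdot s^2ws^{-2}w^{-1}=v_m^2,\qquad
\varphi(a_i^2b_i^2)\,v_i^2=v_{i-1}d_i^{r_i}v_i=v_{i-1}^2 .
\]
Hence $\varphi(\lambda)=\tau^2$. Finally, $v_m$ and $\varphi(c)$ are both homologous to $s^{-1}$.
\end{proof}

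Let $\Delta$ be the labeled graph built on three vertices $0,1,2$ from
\begin{itemize}
\item three $s$--edges $0\to1$, $1\to0$, and $2\to2$,
\item two $w$--edges $0\to0$ and $1\to2$,
\item for each $i$, a directed cycle of $|r_i|$ edges labeled $d_i$, which contains an edge $0\to1$ and whose remaining $|r_i|-2$ vertices are new.
\end{itemize}
This graph is folded, so we may regard $\pi_1(\Delta,0)$ as a subgroup of $H$.

\begin{lemma}\label{lem:graph}
The graph $\Delta$ has the following properties.
\begin{enumerate}[i)]
\item The map $\varphi$ takes $C$ isomorphically onto $\pi_1(\Delta,0)$.
\item The word $\tau$ labels a path from $0$ to $1$, a path from $1$ to $0$, and no other path. In particular, $\tau\notin\varphi(C)$.
\item If a reduced word labels both a loop at $0$ and a loop at $1$, then its exponent sum in $d_1$ is divisible by $r_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
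Each $v_i$ labels paths from $0$ to $1$ and from $1$ to $0$. A path labeled $\tau$ first runs once around the $d_1$--cycle and then leaves it, so it must begin at $0$ or $1$. This proves ii), and also shows that $\varphi(C)\subset\pi_1(\Delta,0)$.

The group $\pi_1(\Delta,0)$ has a basis consisting of the $2m+3$ elements $s^2$, $w$, $\varphi(c)$, $d_i^{r_i}$, and $d_is^{-1}$. All of these lie in $\varphi(C)$, since
\[
d_is^{-1}=\varphi(b_i)\,d_{i+1}^{r_{i+1}}\cdots d_m^{r_m}\,\varphi(c^2).
\]
A surjection between free groups of the same finite rank is an isomorphism, so i) holds.

For iii), follow the two loops simultaneously. Since $\Delta$ is folded, they are always at distinct vertices. At each end of a maximal power $d_1^l$ in the word, these vertices are $0$ and $1$. If $d_1^l$ interchanged $0$ and $1$, then $l\equiv1\equiv-1 \pmod{r_1}$, contrary to $r_1\geq3$. So it fixes both, and $r_1$ divides $l$.
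\end{proof}

\subsection{Gluing two surjections}

We now choose a second basis of $F$. Put $e=a_1^2b_1$ and $a_{m+1}=c$, and set
\begin{gather*}
a_1'=ea_1^{-1}e^{-1},\qquad a_i'=e^2b_ie^{-2}\quad(2\leq i\leq m),\qquad b_i'=e^2a_{i+1}e^{-2}\quad(1\leq i\leq m),\\
c'=e,\qquad x'=xy,\qquad y'=y .
\end{gather*}
These elements form a basis of $C$. Since $(a_1')^2e^2=a_1^2b_1^2$ and $[xy,y]=[x,y]$, we have
\[
(a_1')^2(b_1')^2\cdots(a_m')^2(b_m')^2(c')^2[x',y']=\lambda .
\]

\begin{definition}\label{def:examples}
Given $r\geq5$, let
\[
j=(2m-1)(r-1),\qquad t_1=t,\qquad t_2=t\,a_1\lambda^{-j}.
\]
Let $\alpha$ be the automorphism of $F$ which sends each primed generator to the corresponding unprimed one, and sends $t_2$ to $t$. We define $f^r=(f_1,f_2):F\to H\times H$ by
\[
f_1=\varphi_{(r,2,\dots,2)},\qquad f_2=\varphi_{(r-2,-2,\dots,-2)}\circ\alpha .
\]
\end{definition}

Note that $\alpha$ restricts to an automorphism of $C$ which fixes $\lambda$ and does not depend on $r$. Each $f_i$ is surjective, is injective on $C$, and kills the boundary word $t_i^{-2}\lambda$.

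\begin{theorem}\label{thm:surjective}
For every $r\geq5$, the map $f^r$ is a free splitting homomorphism.
\end{theorem}

\begin{proof}
We must show that the pushout $G=F/N_1N_2$ is trivial. The relations \eqref{eq:relations} hold in $G$. So do their primed versions, in which $t$ is replaced by $V_0'=t_2$ and the exponents are $r-2,-2,\dots,-2$.

We first show that the subgroup $P$ generated by $t_1$ and $t_2$ is all of $G$. It contains $\lambda=t_1^2$, and hence $a_1=t_1^{-1}t_2\lambda^j$. Suppose that it contains $a_1,b_1,\dots,b_{i-1},a_i$ for some $i\leq m$. Then it contains $D_i$, and so it contains $b_i$ by \eqref{eq:relations}. It now contains $e$ and $a_1',b_1',\dots,b_{i-1}',a_i'$. By the primed relations it contains $b_i'$, and therefore $a_{i+1}$. By induction, $P$ contains $c$ and all of the $a_i$ and $b_i$. The last relation of \eqref{eq:relations} and its primed version then give $x\in P$ and $xy\in P$. Thus $P=G$.

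Since $t_1^2=\lambda=t_2^2$, the group $G$ is a quotient of the Klein bottle group, and so is solvable. It remains to show that its abelianization vanishes. We work there, using additive notation.

The relation $V_m=c$ says that $t=\sum_i(a_i+b_i)+c$. The primed version of this sum has the same value, so $t_2=t$. Together with $\lambda=2t$, this gives
\begin{equation}\label{eq:killer}
a_1=2jt .
\end{equation}
Each of $V_i$ and $D_i$ is a tail of the sum $a_1+b_1+\dots+a_m+b_m+c$, and likewise for the primed elements. Setting $D_{m+1}=0$ and comparing tails, we find
\begin{equation}\label{eq:tails}
D_i'=V_i+e,\qquad V_i'=D_{i+1}+e\qquad(1\leq i\leq m).
\end{equation}
For $2\leq i\leq m$, the relations $V_{i-1}-V_i=2D_i$ and $V_{i-1}'-V_i'=-2D_i'$ therefore become
\[
D_{i-1}'=D_i'+2D_i,\qquad D_i=D_{i+1}-2D_i' .
\]
Put $\mu=(-1)^{m-1}D_m'$. By descending induction on $i$, we obtain
\[
D_i'=(-1)^{i-1}(2m-2i+1)\mu,\qquad D_{i+1}=(-1)^{i-1}(2m-2i)\mu\qquad(1\leq i\leq m).
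\]
In particular, $D_1'=(2m-1)\mu$ and $D_1'-D_2=\mu$.

For $i=1$, the relations are $t-V_1=rD_1$ and $t-V_1'=(r-2)D_1'$, where $D_1=t-a_1$ and $D_1'=t+a_1$. Adding them and using \eqref{eq:tails} gives
\[
2t-D_1'-D_2=2rt-2D_1' ,
\]
that is, $\mu=2(r-1)t$. Hence $t+a_1=(2m-1)\mu=2jt$. By \eqref{eq:killer} we conclude that $t_1=t_2=0$. So $G$ is perfect and solvable, and is therefore trivial.
\end{proof}

\section{Twisting and complexity}
\label{section:twisting}

In this section we bound $\kappa(f^r)$ from below. We show that any basis of $F$ determines a letter $\hat t\in CtC$ with respect to which it contains no long power of $\lambda$. If $N_i$ has a primitive element which is short in that basis, then $f_i(\hat t)$ contains no long power of $f_i(t_i)$. For large $j$, this cannot happen for both values of $i$.

\subsection{Measuring twisting}

We make the same definitions in two settings. The first is the Cayley tree of $(C,X)$, with the word $\omega=\lambda$ and unit of length $|\lambda|$. The second is the Cayley tree of $H$, viewed as the target of $f_i$, with the word $\omega=\tau_i:=f_i(t_i)$ and unit of length $2|\tau_i|$.

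Let $L_0$ be the oriented axis of $\omega$, whose stabilizer is $\langle\omega\rangle$. A \emph{line} is a translate of $L_0$. For a group element $g$ and a line $L$, let $\delta_g(L)$ be the signed length of $[1,g]\cap L$, measured in the given unit. The \emph{norm} $\|I\|$ of a segment $I$ is the greatest length, in the same unit, of its intersection with a line. We write $\|g\|$ for $\|[1,g]\|$. We use the following facts freely.
\begin{itemize}
\item The number $\delta_g(L)$ is the signed distance between the projections of $1$ and $g$ to $L$. Hence
\begin{equation}\label{eq:cocycle}
\delta_{gh}(L)=\delta_g(L)+\delta_h(g^{-1}L).
\end{equation}
\item The norm is invariant under translation. If a segment is covered by several segments, then its norm is at most the sum of theirs. In particular, $\|g^{-1}\|=\|g\|$ and $\|gh\|\leq\|g\|+\|h\|$.
\item If the axes of two elements of a free group share a segment at least as long as the sum of their translation lengths, then the elements commute. In particular, distinct lines share fewer than $2|\omega|$ edges.
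\end{itemize}

By Lemma~\ref{lem:graph}, we have $f_i(C)\cap\langle\tau_i\rangle=\langle\tau_i^2\rangle=f_i(\langle\lambda\rangle)$. So the rule $f_i(kL_0)=f_i(k)L_0$ defines an equivariant injection from the lines of $C$ to the lines of $H$. We call the lines in its image \emph{marked}.

\begin{lemma}\label{lem:compare}
There is a constant $K_0\geq1$, depending only on $n$, such that the following hold for $i=1,2$ and all $k\in C$.
\begin{enumerate}[i)]
\item If $L$ is an unmarked line of $H$, then $|\delta_{f_i(k)}(L)|\leq1$.
\item If $L$ is a line of $C$, then $|\delta_{f_i(k)}(f_iL)-\delta_k(L)|\leq K_0$. Hence $\|f_i(k)\|\leq\|k\|+K_0$.
\item If $f_i(k)$ is conjugate to a nonzero power of $\tau_i$, then $k$ is conjugate in $C$ to a nonzero power of $\lambda$.
\item The lines $\tau_1f_1(a_1)L_0$ and $\tau_2f_2(\lambda^ja_1^{-1})L_0$ are unmarked, for $f_1$ and $f_2$ respectively.
\end{enumerate}
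\end{lemma}

\begin{proof}
Write $\tau=\tau_i$, and let $T$ be the subtree spanned by $f_i(C)$. It maps to the corresponding graph $\Delta$ preserving labels, and its vertices over $0$ are the elements of $f_i(C)$. Suppose that a line $L$ shares $2|\tau|$ edges with $T$. Then $T$ contains a segment $[g,g\tau]$ with $L=gL_0$. By Lemma~\ref{lem:graph}~ii), one of $g$ and $g\tau$ lies over $0$, so $L$ is marked. This proves i). In the situation of iii), the axis of $f_i(k)$ is a line contained in $T$, so it equals $f_iL$ for some $L$. Then $k$ stabilizes $L$, which proves iii).

For ii), let $\Phi$ be the map of Cayley trees induced by $f_i|_C$. Since $\alpha|_C$ does not depend on $r$, each edge is sent to a path of at most $A|\tau|$ edges, where $A$ depends only on $n$. As $f_i|_C$ is injective, the Bounded Cancellation Lemma (\cite{Cooper}, \cite[Lem.~3.1]{BFH}) says that $\Phi[\xi,\xi']$ lies within $B=(2n-1)A|\tau|$ edges of $[\Phi\xi,\Phi\xi']$, for all vertices $\xi,\xi'$.

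Write $L=gL_0$, and put coordinates on $L$ and $f_iL$ with origins $g$ and $f_i(g)$, using our units. Let $\xi$ be a vertex, and suppose that its projection $\xi_0$ to $L$ has coordinate in $[l,l+1)$, with $l\in\mathbb Z$. For large $q$, the point $\xi_0$ lies on all three sides of the triangle with vertices $\xi$ and $g\lambda^{\pm q}$. So $\Phi\xi_0$ is within $B$ edges of the center of the triangle with vertices $\Phi\xi$ and $f_i(g)\tau^{\pm2q}$. This center is the projection of $\Phi\xi$ to $f_iL$. On the other hand, $\Phi\xi_0$ is within $A|\lambda||\tau|$ edges of $f_i(g)\tau^{2l}$, which has coordinate $l$. Since the unit in $H$ is $2|\tau|$, the coordinates of the two projections differ by an amount bounded in terms of $n$ alone. Taking $\xi=1$ and $\xi=k$ gives ii).

For iv), suppose that $\tau f_i(k)L_0$ is marked. Then $f_i(k)\in\tau^{-1}f_i(C)\langle\tau\rangle$, so $f_i(k)$ labels a path in $\Delta$ from $1$ to either $0$ or $1$. It also labels a loop at $0$, and $\Delta$ is folded, so this path ends at $1$. By Lemma~\ref{lem:graph}~iii), the exponent sum of $d_1$ in $f_i(k)$ is divisible by $r$ when $i=1$, and by $r-2$ when $i=2$. However, this sum is $r-1$ for $f_1(a_1)$. Since $a_1^{-1}$ is conjugate to $a_1'$, it is $2j(r-2)+(r-3)$ for $f_2(\lambda^ja_1^{-1})$.
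\end{proof}

\subsection{Positioning a basis}

For any $\hat t\in CtC$ we have $F=C*\langle\hat t\rangle$. Each element of $F$ is thus uniquely of the form
\[
k_0\,\hat t^{\,\epsilon_1}k_1\cdots\hat t^{\,\epsilon_l}k_l,\qquad k_\nu\in C,\quad \epsilon_\nu=\pm1,
\]
where $k_\nu\neq1$ whenever $0<\nu<l$ and $\epsilon_\nu\neq\epsilon_{\nu+1}$. We call the $k_\nu$ its \emph{syllables}. An element which is not conjugate into $C$ is conjugate to a word $\hat t^{\,\epsilon_1}k_1\cdots\hat t^{\,\epsilon_l}k_l$ satisfying the same condition with indices modulo $l$. This \emph{cyclic form} is unique up to rotation. In a cyclic form, we call $k_\nu$ a \emph{turning syllable} if $\epsilon_\nu\neq\epsilon_{\nu+1}$, and we call $k_\nu^{\epsilon_\nu}$ a \emph{straight syllable} if $\epsilon_\nu=\epsilon_{\nu+1}$.

We need two standard properties of the surface word $\lambda$. First, no nonzero power of $\lambda$ lies in a proper free factor of $C$. Indeed, free factors are closed under taking roots, and the closed surface group $C/\langle\!\langle\lambda\rangle\!\rangle$ has no infinite cyclic free factor. Second, the Whitehead graph of $\lambda$ is a single cycle through all of $X^\pm$. This is the graph with an edge from $\zeta^{-1}$ to $\zeta'$ for each pair $\zeta\zeta'$ of cyclically consecutive letters of $\lambda$.

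The next lemma is the last-fold argument of \cite{HW}, which we include for completeness.

\begin{lemma}\label{lem:fold}
Let $Y$ and $Z$ be bases of $F$. Write the elements of $Y$ as reduced words in $Z$, and suppose that one of them has length greater than one. Then there are a letter $z\in Z^\pm$ and a $Z$--labeled graph $\Theta$ with two vertices $o_0,o_1$ such that
\begin{enumerate}[i)]
\item $\Theta$ has a $z$--loop at $o_0$, a $z$--edge from $o_0$ to $o_1$, and one further edge for each element of $Z\setminus\{z^{\pm1}\}$,
\item every word of $Y$ labels a closed path in $\Theta$,
\item if $Z'$ is the basis obtained by replacing each $\zeta\in Z\setminus\{z^{\pm1}\}$ with $z^\beta\zeta z^{-\gamma}$, where the $\zeta$--edge runs from $o_\beta$ to $o_\gamma$, then one of $Y$ and $zYz^{-1}$ has smaller total length in $Z'$ than $Y$ has in $Z$. Words which were cyclically reduced remain so.
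\end{enumerate}
\end{lemma}

\begin{proof}
The wedge of circles labeled by the words of $Y$ folds onto the rose labeled by $Z$. At least one fold is needed, and every fold is a homotopy equivalence. Let $\Theta$ be the graph just before the last fold. That fold identifies two edges with a common label $z$, a common initial vertex $o_0$, and distinct terminal vertices. This gives i) and ii).

Collapsing the $z$--edge from $o_0$ to $o_1$ gives a rose whose petals represent $Z'$. The closed paths of ii) then spell $Y$ or $zYz^{-1}$, according as the wedge point maps to $o_0$ or $o_1$. At least one of them crosses the collapsed edge, so the total length decreases. Finally, collapsing an edge which is not a loop takes cyclically reduced closed paths to cyclically reduced closed paths.
\end{proof}

In the setting of Lemma~\ref{lem:fold}, we let $E\subset Z^\pm\setminus\{z^{\pm1}\}$ be the set of letters other than $z^{-1}$ which label an oriented edge leaving $o_1$.

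\begin{lemma}\label{lem:position}
For every basis $Y$ of $F$, there are an element $\hat t\in CtC$ and a conjugate $gYg^{-1}$ such that every syllable of every element of $gYg^{-1}$ has norm at most $1$.
\end{lemma}

\begin{proof}
Choose $\hat t$ and a conjugate of $Y$, still called $Y$, so as to minimize the total length of $Y$ in $Z=X\cup\{\hat t\}$. Suppose that some syllable has norm greater than $1$. Then it contains every pair of cyclically consecutive letters of $\lambda$, or every such pair of $\lambda^{-1}$. Apply Lemma~\ref{lem:fold}. The syllable labels a path in $\Theta$, and $z^{-1}$ is the only letter which leaves both vertices. Hence each edge of the Whitehead graph of $\lambda$ which avoids $z^{-1}$ has both ends in $E$ or neither.

Suppose that $z\in X^\pm$. The Whitehead graph stays connected when $z^{-1}$ is removed, and $z\notin E$. So $E\cap X^\pm=\emptyset$, and $Z'$ consists of $X$ and an element of $CtC$. Suppose instead that $z=\hat t^{\,\pm1}$. Then $E$ is empty or equal to $X^\pm$, so $Z'$ is $Z$ or $zZz^{-1}$. In each case, Lemma~\ref{lem:fold}~iii) contradicts minimality.
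\end{proof}

\begin{lemma}\label{lem:primitive}
Let $p\in F$ be primitive and not conjugate into $C$, and let $\hat t\in CtC$. Let $k$ be either a turning syllable of $p$, or a quotient $k_1^{-1}k_2$ of two straight syllables of $p$. Then $k$ is not conjugate to a nonzero power of $\lambda$.
\end{lemma}

\begin{proof}
Changing $\hat t$ within $CtC$ only conjugates $k$, so we may choose $\hat t$ freely. Consider triples consisting of a basis $\hat X$ of $C$, an element $\hat t\in CtC$, and a basis $Y$ of $F$ containing a conjugate of $p$ which is cyclically reduced in $Z=\hat X\cup\{\hat t\}$. Choose a triple minimizing the total length of $Y$ in $Z$. If $Y\subset Z^\pm$, then $p$ is conjugate to $\hat t^{\,\pm1}$ and $k=1$.

Otherwise, apply Lemma~\ref{lem:fold}. If $z\in\hat X^\pm$, then $Z'$ again consists of a basis of $C$ and an element of $CtC$, contradicting minimality. So $z=\hat t^{\,\pm1}$. As in the previous proof, minimality also shows that $E$ is neither empty nor all of $\hat X^\pm$.

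Let $\Theta_0$ be obtained from $\Theta$ by deleting the two $z$--edges. The cyclically reduced conjugate of $p$ labels a closed path in $\Theta$, so each turning or straight syllable labels a path in $\Theta_0$. Both $z$--edges begin at $o_0$. Thus the paths for the straight syllables all end at $o_0$ if $z=\hat t$, and all begin at $o_0$ if $z=\hat t^{\,-1}$. In every case, a conjugate of $k$ is represented by the label of a path in $\Theta_0$.

Add to $\Theta_0$ an edge from $o_0$ to $o_1$ with empty label. The resulting graph has fundamental group $C$, and it has no vertex of valence one, by the condition on $E$. A conjugate of $k$ is represented by a loop crossing the new edge at most once. If the loop misses that edge, then it lies in a subgraph of smaller rank. If it crosses once, then it is primitive. Either way, $k$ lies in a proper free factor of $C$.
\end{proof}

\subsection{Relations with small syllables}

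In this subsection we fix $i$ and work in the Cayley tree of $H$, with $\tau=\tau_i$.

\begin{lemma}\label{lem:overlap}
Let $k\in H$ be nontrivial and not conjugate to a power of $\tau$, and let $M\geq4\|k\|+1$. Let $g,g'\in H$, and suppose that either $g=g'$ or $\|[1,g]\cap[1,g']\|>M$. Then
\[
\|[1,g]\cap k[1,g']\|\leq M .
\]
\end{lemma}

\begin{proof}
Write $k=\eta\bar k\eta^{-1}$ as a reduced word, with $\bar k$ cyclically reduced. Then $\eta$ and $\bar k$ have norm at most $\|k\|$. Since $\bar k$ stabilizes no line, its axis shares fewer than $|\bar k|+|\tau|$ edges with any line. Such an intersection is covered by two translates of $[1,\bar k]$ and at most $|\tau|$ further edges. Hence $\|\bar k^l\|\leq2\|k\|+1$ and $\|k^l\|\leq M$ for all $l$.

Let $S=\bigcup_l[1,k^l]$. This is a $k$--invariant subtree, and every segment of $S$ starting at $1$ has norm at most $M$. By hypothesis, $g$ and $g'$ therefore have the same projection $\xi$ to $S$. The points of $[1,g]$ outside $S$ project to $\xi$, while the points of $k[1,g']$ outside $S$ project to $k\xi\neq\xi$. So the intersection lies in $[1,\xi]$.
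\end{proof}

\begin{lemma}\label{lem:chain}
Let $g_1,k_1,\dots,g_l,k_l\in H$, with indices modulo $l\geq1$. Suppose that for every $\nu$,
\[
\|k_\nu\|\leq M,\qquad \|[1,g_\nu^{-1}]\cap k_\nu[1,g_{\nu+1}]\|\leq M',\qquad \|g_\nu\|>2(M+M').
\]
Then $g_1k_1\cdots g_lk_l\neq1$.
\end{lemma}

\begin{proof}
Otherwise there is a closed path $I_1J_1\cdots I_lJ_l$ in the tree, where $I_\nu$ and $J_\nu$ are geodesics labeled $g_\nu$ and $k_\nu$. The set $I_\nu\cap(J_\nu\cup I_{\nu+1})$ is a terminal segment of $I_\nu$ of norm at most $M+M'$. Likewise, $I_\nu\cap(I_{\nu-1}\cup J_{\nu-1})$ is an initial segment of norm at most $M+M'$. So some edge $e_\nu$ of $I_\nu$ lies in neither.

Orient $e_\nu$ along $I_\nu$, and let $U_\nu$ be the half-tree in front of it. Then $e_{\nu+1}$ lies in front of $e_\nu$, and $e_\nu$ lies behind $e_{\nu+1}$. Thus $U_{\nu+1}\subsetneq U_\nu$ for every $\nu$ modulo $l$, which is absurd.
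\end{proof}

\begin{proposition}\label{prop:short}
Let $p\in N_i$ be primitive, and let $\hat t\in CtC$. If every syllable in the cyclic form of $p$ has norm at most $R$, then
\[
\|f_i(\hat t)\|\leq14M,\qquad\text{where } M=4(3R+K_0)+1 .
\]
\end{proposition}

\begin{proof}
Since $f_i$ is injective on $C$, the element $p$ is not conjugate into $C$, and so has a cyclic form. We identify elements of $C$ with their images in $H$, and put $g=f_i(\hat t)$. Note that $g\notin f_i(C)$, by Lemma~\ref{lem:graph}~ii). The cyclic form of $p$ gives a relation
\begin{equation}\label{eq:relation}
g^{\epsilon_1}k_1\cdots g^{\epsilon_l}k_l=1 .
\end{equation}
By Lemma~\ref{lem:compare}~ii), a product of at most three syllables or their inverses has norm at most $3R+K_0$ in $H$. By Lemma~\ref{lem:primitive} and Lemma~\ref{lem:compare}~iii), no turning syllable and no quotient of straight syllables is conjugate to a nonzero power of $\tau$.

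We claim that every straight syllable $k_0$ satisfies
\begin{equation}\label{eq:straight}
\|[1,g^{-1}]\cap k_0[1,g]\|\leq6M .
\end{equation}
Suppose not. The element $h=gk_0$ is nontrivial. Write it as a reduced word $\eta\bar h\eta^{-1}$, with $\bar h$ cyclically reduced. The translate by $k_0^{-1}$ of the segment in \eqref{eq:straight} is $[k_0^{-1},h^{-1}]\cap[1,hk_0^{-1}]$. It is covered by $[1,h^{-1}]\cap[1,h]=[1,\eta]$ and two translates of $[1,k_0^{-1}]$. Hence $\|\eta\|>4M$.

Substitute $g=hk_0^{-1}$ in \eqref{eq:relation}. A turning syllable $k$ becomes $k$ or $k_0^{-1}kk_0$, and a straight syllable $k$ becomes $k_0^{-1}k$. Only straight syllables can become trivial, and where they do we combine the adjacent powers of $h$. They do not all disappear, since $H$ is torsion free. We obtain a cyclic relation
\[
h^{n_1}k_1'\cdots h^{n_q}k_q'=1,
\]
in which each $n_\nu$ is nonzero and Lemma~\ref{lem:overlap} applies to each $k_\nu'$ with the constant $M$. Every nonzero power of $h$ begins with $\eta$. So that lemma gives $\|[1,h^{-n_\nu}]\cap k_\nu'[1,h^{n_{\nu+1}}]\|\leq M$, while $\|h^{n_\nu}\|>4M$. This contradicts Lemma~\ref{lem:chain} with $M'=M$, and proves the claim.

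We now return to \eqref{eq:relation} and put $g_\nu=g^{\epsilon_\nu}$. At a straight syllable, the intersection appearing in Lemma~\ref{lem:chain} has norm at most $6M$, by \eqref{eq:straight}. At a turning syllable we have $g_\nu^{-1}=g_{\nu+1}$, so it has norm at most $M$, by Lemma~\ref{lem:overlap}. Lemma~\ref{lem:chain} with $M'=6M$ then shows that $\|g\|\leq14M$.
\end{proof}

\subsection{Comparing the two coordinates}

\begin{theorem}\label{thm:complexity}
There is a constant $K$, depending only on $n$, such that $\kappa(f^r)\geq r/K$ for all $r\geq5$.
\end{theorem}

\begin{proof}
Let $N=\kappa(f^r)$, and choose a basis $Y$ and primitive elements $p_i\in N_i$ of length at most $N$ in $Y$. For real numbers $A$ and $B$, we write $A\approx B$ if $|A-B|$ is at most $N$ times a constant depending only on $n$.

After conjugating $Y$, $p_1$, and $p_2$, Lemma~\ref{lem:position} provides $\hat t\in CtC$ for which all syllables of elements of $Y$ have norm at most $1$. A syllable of a product of two elements is a product of at most one syllable from each. So the syllables of $p_i$ have norm at most $N$, and those of its cyclic form have norm at most $2N$. By Proposition~\ref{prop:short}, we have $\|f_i(\hat t)\|\approx0$ for $i=1,2$.

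Put $k=\lambda^ja_1^{-1}$, so that $t_1=t_2k$. We may then write
\[
\hat t=u\,t_1u_1=u\,t_2u_2,\qquad u,u_1,u_2\in C,\qquad u_2=ku_1 .
\]
For any line $L$ of $H$, equation \eqref{eq:cocycle} gives
\[
\delta_{f_i(\hat t)}\bigl(f_i(u)\tau_iL\bigr)=-\delta_{f_i(u^{-1})}(\tau_iL)+\delta_{\tau_i}(\tau_iL)+\delta_{f_i(u_i)}(L).
\]
The middle term has absolute value less than $1$, and therefore
\[
\delta_{f_i(u_i)}(L)\approx\delta_{f_i(u^{-1})}(\tau_iL).
\]
First take $L=L_0$, which is fixed by $\tau_i$. By Lemma~\ref{lem:compare}~ii), we obtain the following estimates in $C$:
\begin{equation}\label{eq:same}
\delta_{u_1}(L_0)\approx\delta_{u^{-1}}(L_0)\approx\delta_{u_2}(L_0).
\end{equation}
Next take $L=f_1(a_1)L_0$ for $i=1$, and $L=f_2(k)L_0$ for $i=2$. In both cases $\tau_iL$ is unmarked, by Lemma~\ref{lem:compare}~iv). Parts i) and ii) of that lemma give
\begin{equation}\label{eq:zero}
\delta_{u_1}(a_1L_0)\approx0,\qquad\delta_{u_2}(kL_0)\approx0 .
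\end{equation}

We now compute the two ends of \eqref{eq:same} using \eqref{eq:cocycle} and \eqref{eq:zero}. Since $u_2=\lambda^ja_1^{-1}u_1$, we have
\[
\delta_{u_2}(L_0)=j+\delta_{a_1^{-1}}(L_0)+\delta_{u_1}(a_1L_0)\approx j .
\]
Since $u_1=a_1\lambda^{-j}u_2$, we have
\[
\delta_{u_1}(L_0)=\delta_{a_1}(L_0)+\delta_{\lambda^{-j}}(a_1^{-1}L_0)+\delta_{u_2}(kL_0)\approx0 .
\]
Here the middle term has absolute value at most $2$, because $[1,\lambda^{-j}]\subset L_0$ and $a_1^{-1}L_0\neq L_0$. By \eqref{eq:same}, we conclude that $j\approx0$. As $j\geq r-1$, the theorem follows.
\end{proof}

\begin{theorem}\label{thm:main}
For every $n\geq3$, there are infinitely many equivalence classes of free splitting homomorphisms $F_{2n}\to F_n\times F_n$. In particular, Conjecture~\ref{conj:GK} fails for every $n\geq3$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:surjective}, each $f^r$ is a free splitting homomorphism. Complexity is an invariant of equivalence, so by Theorem~\ref{thm:complexity} each equivalence class contains $f^r$ for only finitely many $r$.
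\end{proof}

\begin{remark}[Strong irreducibility]
For $r>K$, no basis of $F$ contains both an element of $N_1$ and an element of $N_2$. If primitive elements of the kernels are regarded as compressing disks, then this is the analog of a strongly irreducible Heegaard splitting. By Waldhausen's theorem, $S^3$ has no such splitting of genus greater than one.
\end{remark}

\section{Examples}
\label{section:examples}

We now specialize to $n=3$, where $m=1$ and $j=r-1$. We drop the subscripts from $a_1$, $b_1$, and $d_1$.

\begin{example}
In the free group $H=\langle d,s,w\rangle$, put
\[
v=sws^{-2}w^{-1},\qquad \sigma=sws^{-1}w^{-1}s^{-1},\qquad \theta=d^{r-2}vd^{-1}.
\]
The automorphism $\alpha$ of Definition~\ref{def:examples} fixes $y$ and satisfies
\[
\alpha(a)=c^{-1}a^{-1}c,\quad\alpha(b)=c^{-1}a^2c^2,\quad\alpha(c)=c^{-2}bc^2,\quad\alpha(x)=xy^{-1},\quad\alpha(t)=t\lambda^{r-1}c^{-1}ac .
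\]
The map $f^r$ is therefore given by
\begin{itemize}
\item $f^r(a)=(d^rvd^{-1},\ \sigma^{-1}\theta^{-1}\sigma)$,
\item $f^r(b)=(dv^{-1},\ \sigma^{-1}\theta^2\sigma^2)$,
\item $f^r(c)=(\sigma,\ \sigma^{-2}dv^{-1}\sigma^2)$,
\item $f^r(x)=(s^2,\ s^2w^{-1})$,
\item $f^r(y)=(w,\ w)$,
\item $f^r(t)=(d^rv,\ (d^{r-2}v)^{2r-1}\sigma^{-1}\theta\sigma)$.
\end{itemize}
These six elements generate $H\times H$ for every $r\geq5$. For all but finitely many $r$, they are not Nielsen equivalent to the union of bases of the two factors.
\end{example}

\begin{example}\label{ex:presentation}
The kernel of $\varphi$ is normally generated by the last two relations of \eqref{eq:relations}, together with $c^{-1}=(Sy)S(Sy)^{-1}$, where $S=c^{-2}V_1$. Indeed, the quotient by these relations is generated by $D_1$, $S$, and $y$, which map to a basis of $H$. The eliminations in the proof of Theorem~\ref{thm:surjective} thus lead to a presentation of the trivial group with two generators and two relators. Define words in $t_1,t_2$ successively by
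\begin{gather*}
a=t_1^{-1}t_2t_1^{2r-2},\qquad b=a^{-1}(a^{-1}t_1)^r,\qquad e=a^2b,\qquad a'=ea^{-1}e^{-1},\\
b'=(a')^{-1}\bigl((a')^{-1}t_2\bigr)^{r-2},\qquad c=e^{-2}b'e^2,\\
s_1=c^{-2}(ab)^{-1}t_1,\qquad s_2=e^{-2}(a'b')^{-1}t_2,\qquad y=s_1^{-2}s_2^2 .
\end{gather*}
The presentation is
\[
\left\langle t_1,t_2\;\middle|\; c\,(s_1y)s_1(s_1y)^{-1},\ \ e\,(s_2y)s_2(s_2y)^{-1}\right\rangle .
\]
\end{example}

\section{Final Remarks and Questions}
\label{section:remarks}

The maps $\varphi$ also make sense for $m=0$, that is, for $n=2$. One may glue two of them by taking $c'=c$, $x'=xy$, $y'=y$, and $t_2=tc\lambda^{-j}$. However, the pushout then maps onto $\mathbb Z/(2j-1)$, so it is nontrivial when $j$ is large. For $n\geq3$, it is the exponent $r$ which cancels this homology.

\begin{question}[Rank Two]
Is every surjection $F_4\to F_2\times F_2$ standard?
\end{question}

A free splitting homomorphism can be stabilized by adding a new free generator to each factor of the target, and two new generators to the source which map to them. Every stabilized map has complexity $1$, so our invariant says nothing about stable equivalence.

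\begin{question}[Stabilization]
Do the maps $f^r$ become standard after stabilization? Are the presentations of Example~\ref{ex:presentation} Andrews--Curtis trivial?
\end{question}

\end{document}
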